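\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand\JJ{\mathcal{J}}
\newcommand\GG{\mathcal{G}}
\newcommand\HH{\mathbb{H}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\Isom{Isom}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\osc{osc}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\eu{eu}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Critical regularity of Kleinian actions]{Critical regularity and rigidity of Kleinian actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a ``Three Halves Theorem'' for circle actions of cocompact Kleinian groups that admit a Cannon--Thurston map, such as the universal circle action of a closed fibered hyperbolic $3$--manifold. No such action is of class $C^{1+\alpha}$ with $\alpha>1/2$, and each minimal one has exactly one $C^{3/2}$ model. As a consequence, there is a word-hyperbolic group whose critical regularity on the circle equals $3/2$ and is attained by a unique action.
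\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the regularity of the circle actions that accompany closed hyperbolic $3$--manifolds. We determine the best H\"older exponent for these actions and show that it is achieved in only one way. Group actions on $S^1=\R/\Z$ are assumed to preserve orientation, although conjugacies may reverse it. A diffeomorphism is of class $C^{1+\alpha}$ if its derivative is $\alpha$--H\"older, and $C^{3/2}$ means $C^{1+1/2}$.

Our results are phrased in the following language.

\begin{defn}\label{defn:main}
\begin{enumerate}
\item A \emph{cocompact Kleinian group} is a discrete cocompact subgroup $\Gamma$ of $\Isom(\HH^3)$. Torsion is allowed.
\item An action of $\Gamma$ on $S^1$ is a \emph{Cannon--Thurston action} if there is a continuous $\Gamma$--equivariant map $\Omega\colon S^1\to S^2=\partial\HH^3$.
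\item Let $p\ge1$. A function $u\colon S^1\to\R$ has \emph{finite $p$--variation} if the sums $\sum_i\osc(u,I_i)^p$ are bounded as $\{I_i\}$ ranges over finite families of disjoint closed arcs. Here $\osc(u,I)=\sup_Iu-\inf_Iu$.
\item An action is of \emph{class $V_p$} if each element $g$ has a finite positive right derivative $D^+g$ everywhere, and $\log D^+g$ has finite $p$--variation.
\end{enumerate}
\end{defn}

Actions of class $C^{1+\alpha}$ are of class $V_{1/\alpha}$. Piecewise linear, piecewise projective and $C^{1+\mathrm{bv}}$ actions are of class $V_1$.

If a closed orientable hyperbolic $3$--manifold $M$ fibers over the circle, then $\pi_1(M)$ acts on the boundary circle of the fiber group. This is the \emph{Nielsen action}, and the map $\Omega$ was constructed for it by Cannon and Thurston~\cite{CT}. By Agol's theorem~\cite{Agol}, every closed hyperbolic $3$--manifold has a finite cover of this kind. More generally, a quasigeodesic flow on $M$ has a universal circle~\cite{CalFlows}, and Frankel~\cite{Frankel} showed that the action on it is a Cannon--Thurston action.

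Calegari~\cite{CalProblems} asked how good the analytic quality of a universal circle action can be. For the Nielsen action, class $C^3$ is ruled out by the rigidity theorem of Ghys~\cite{Ghys}, and class $C^2$ is also known to be impossible; see the discussion in~\cite{BKKT}. In the other direction, Fenley, Mann and Potrie~\cite{FMP} recently built codimension one Anosov flows from Cannon--Thurston maps, and their construction makes the circle action $C^{1+\alpha}$ for some $\alpha>0$. We close the gap between these bounds for all minimal Cannon--Thurston actions.

\begin{thm}[Three Halves]\label{thm:main}
For each Cannon--Thurston action $\rho$ of a cocompact Kleinian group, the following hold.
\begin{enumerate}
\item\label{p:exist} If $\rho$ is minimal, then it is topologically conjugate to a $C^{3/2}$ action.
\item\label{p:sharp} No topological conjugate of $\rho$ is of class $V_p$ with $p<2$. In particular, none is of class $C^{1+\alpha}$ with $\alpha>1/2$.
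\item\label{p:rigid} If $\rho$ is of class $C^{3/2}$, then it is minimal, and every homeomorphism conjugating $\rho$ to a $C^{3/2}$ action is a $C^{3/2}$ diffeomorphism.
\end{enumerate}
\end{thm}

Part~\eqref{p:exist} comes from parametrizing the sphere-filling curve $\Omega$ by area. The idea of smoothing the action through $\Omega$ belongs to~\cite{FMP}, and we claim no novelty for this part; we include its short proof because we need the exact exponent. The new statements are \eqref{p:sharp} and~\eqref{p:rigid}. We do not treat cusped manifolds, or universal circles that are not known to admit a map $\Omega$.

The \emph{critical regularity} of a group on the circle is the supremum of the exponents $r$ for which it embeds into $\Diff^r_+(S^1)$. Kim and Koberda~\cite{KK} realized every real value $r\ge1$ by a finitely generated group. Finitely presented examples with non-integer values occur among nilpotent groups; see Jorquera--Navas--Rivas~\cite{JNR} and Escayola--Kleptsyn~\cite{EK}. Those obstructions rely on commuting elements, and we know of no word-hyperbolic group for which a non-integer value had been computed. Theorem~\ref{thm:main} supplies one.

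\begin{thm}\label{thm:group}
There is a cocompact Kleinian group, in particular a word-hyperbolic group, that embeds into $\Diff^{3/2}_+(S^1)$ but into no $\Diff^{1+\alpha}_+(S^1)$ with $\alpha>1/2$. Any two of its embeddings into $\Diff^{3/2}_+(S^1)$ are conjugate by a $C^{3/2}$ diffeomorphism.
\end{thm}

For fibered manifolds, the topological hypothesis can be replaced by a numerical one. We write $\eu$ for the Euler number of a surface group action.

\begin{cor}\label{cor:euler}
Let $M$ be a closed orientable hyperbolic $3$--manifold that fibers over the circle with connected fiber $\Sigma$, and consider actions $\rho$ of $\pi_1(M)$ on $S^1$ satisfying
$$|\eu(\rho|_{\pi_1(\Sigma)})|=|\chi(\Sigma)|.$$
There is no such action of class $C^{1+\alpha}$ with $\alpha>1/2$. There is exactly one of class $C^{3/2}$, up to $C^{3/2}$ conjugacy.
\end{cor}

At the critical exponent, the circle action remembers the hyperbolic metric.

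\begin{cor}\label{cor:length}
In a Cannon--Thurston action of class $C^{3/2}$, if an element $g$ of infinite order fixes $x\in S^1$, then $|\log Dg(x)|$ is twice the translation length of $g$ in $\HH^3$.
\end{cor}

The proof of Theorem~\ref{thm:main} parallels an idea of Dinamarca, Escayola, Kim and Koberda~\cite{DEKK}, who showed that hyperbolic $3$--manifold groups have no faithful piecewise linear actions on $S^1$. They regard the jumps of the logarithm of the slope as a finitely supported cocycle on an orbit graph. When the graph has one end, a potential for this cocycle is constant at infinity, and they use the potential to remove breakpoints. Filimonov and Kleptsyn~\cite{FK} had used one-endedness in a related way for the Schwarzian derivative.

A differentiable action has no breakpoints, so we measure jumps across arcs. The resulting cocycle is not finitely supported, but it is bounded in $\ell^2$ on the relevant part of each sphere in $\Gamma$. One-endedness is replaced by a Poincar\'e inequality on $S^2$, as in Pansu's work on $L^p$--cohomology~\cite{Pansu}. Above the exponent $3/2$ the potential is again constant at infinity, which is impossible. At the exponent $3/2$, its nonconstancy forces many group elements to contract length and area at the same rate, in the spirit of Mostow's argument~\cite{Mostow}. We then finish with a blow-up at a density point, of the kind used by Shub and Sullivan~\cite{SS}.

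\subsection{AI disclosure}
This paper was written by an AI system. Much of the account of earlier work, including that of~\cite{CalProblems} and~\cite{FMP}, is from memory. The proofs depend only on textbook facts and on the classical results stated in Section~\ref{s:euler}.

\section{Cannon--Thurston maps and area}\label{s:area}

This section collects the geometric estimates on which everything else rests. Here and in Section~\ref{s:jump} we fix a cocompact Kleinian group $\Gamma$, a Cannon--Thurston action of it, and a map $\Omega$. Since $\Gamma$ acts minimally on $S^2$, the map $\Omega$ is onto; in particular, the action on $S^1$ is faithful. Arcs are proper subsets of $S^1$, and $|I|$ is the length of an arc $I$. The constants implicit in $\lesssim$ and $\asymp$ do not depend on the integers, points or arcs under consideration.

\subsection{Basic facts on Kleinian groups}
We use the ball model with center $o$. The sphere $S^2$ carries the chordal metric and the normalized area measure $\sigma$. The conformal factor $|g'|$ of an isometry $g$ on $S^2$ satisfies
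\begin{equation}\label{eq:poisson}
|g'(\zeta)|=\frac{1-|g^{-1}o|^2}{|g^{-1}o-\zeta|^2},\qquad
|g\zeta-g\eta|^2=|g'(\zeta)|\,|g'(\eta)|\,|\zeta-\eta|^2,
\end{equation}
and $|g'|^2$ is the Jacobian of $g$ with respect to $\sigma$.

For $\xi\in S^2$ and an integer $n\ge0$, let $p_n(\xi)$ be the point at hyperbolic distance $n$ from $o$ in the direction of $\xi$. Choose $R$ so that the orbit $\Gamma o$ is $R$--dense, and enumerate $\Gamma$ starting with the identity. Let $g_n^\xi$ be the first element $g$ with $d(g\,p_n(\xi),o)\le R$. This is a Borel function of $\xi$ taking finitely many values for each $n$, and $g_0^\xi=1$. We fix a finite symmetric generating set $S_0$ of $\Gamma$ containing the identity.

\begin{lem}\label{lem:rays}
There are a finite set $S\subseteq\Gamma$ and a constant $c_0>0$ with the following properties.
\begin{enumerate}
\item\label{p:der} For all $\zeta\in S^2$ we have $|(g_n^\xi)'(\zeta)|\asymp e^{-n}(e^{-n}+|\xi-\zeta|)^{-2}$.
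\item\label{p:nbr} The set $Sg_n^\xi$ contains $g_{n+1}^\xi$, contains $g_n^\eta$ whenever $|\xi-\eta|\le e^{-n}$, and contains $g_n^{s\xi}s$ for each $s\in S_0$.
\item\label{p:shadow} For each $g\in\Gamma$ we have $\sigma\{\xi: g_n^\xi=g\}\lesssim e^{-2n}$.
\item\label{p:blow} If $K\subseteq S^2$ is connected, $\xi\in K$ and $\diam K>2e^{-n}$, then $\diam g_n^\xi K\ge c_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The logarithm of the first expression in \eqref{eq:poisson} is $1$--Lipschitz in the point $g^{-1}o$ for the hyperbolic metric, being a Busemann function up to sign. We may therefore replace $(g_n^\xi)^{-1}o$ by $p_n(\xi)$. Part~\eqref{p:der} follows, because $1-|p_n(\xi)|\asymp e^{-n}$ and $|p_n(\xi)-\zeta|\asymp e^{-n}+|\xi-\zeta|$.

Hyperbolic trigonometry gives
$$2\sinh\bigl(d(p_n(\xi),p_n(\eta))/2\bigr)=|\xi-\eta|\sinh n.$$
Hence the set in \eqref{p:shadow} has diameter $\lesssim e^{-n}$, which proves that part. The same formula bounds $d(p_n(\xi),p_n(\eta))$ when $|\xi-\eta|\le e^{-n}$. We also have $d(p_n(\xi),p_{n+1}(\xi))=1$, and $d(p_n(s\xi),s\,p_n(\xi))\le d(o,so)$ since the two rays are asymptotic. So each element listed in \eqref{p:nbr} has the form $t\,g_n^\xi$ with $d(o,to)$ uniformly bounded, and there are finitely many such $t$.

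For \eqref{p:blow}, choose $\zeta\in K$ with $|\xi-\zeta|=e^{-n}$. By \eqref{p:der} and \eqref{eq:poisson}, the images of $\xi$ and $\zeta$ are at distance $\asymp1$.
\end{proof}

By uniform continuity, there is $\ell_0>0$ such that every arc $I$ with $\diam\Omega(I)\ge c_0$ has length at least $\ell_0$.

\subsection{The area measure}
We begin with two topological properties of $\Omega$.

\begin{lem}\label{lem:gaps}
If $\Lambda\subseteq S^1$ is nonempty, closed and invariant, then $\Omega$ is constant on each component of $S^1\setminus\Lambda$.
\end{lem}

\begin{proof}
Suppose that $\Omega$ is not constant on a component $I$, and let $\xi\in\Omega(I)$. By Lemma~\ref{lem:rays}\eqref{p:blow}, the component $g_n^\xi I$ has length at least $\ell_0$ for all large $n$. There are finitely many such components, so for some $k$ and infinitely many $n$ the element $h_n=(g_n^\xi)^{-1}g_k^\xi$ stabilizes $I$. Since $h_no\to\xi$, the infinite set $\Omega(I)$ lies in the limit set of the stabilizer of $I$. But this stabilizer fixes an endpoint of $I$, and hence a point of $S^2$. A discrete group fixing a point of $S^2$ has at most two limit points, a contradiction.
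\end{proof}

\begin{lem}\label{lem:fibers}
Apart from countably many values of $\xi$, the fibers $\Omega^{-1}(\xi)$ have uniformly bounded cardinality.
\end{lem}

\begin{proof}
Only countably many fibers contain a nondegenerate arc. Suppose that $\Omega^{-1}(\xi)$ contains no such arc, and cut $S^1$ at $k\ge2$ of its points. Each of the $k$ resulting closed arcs has a nondegenerate connected image containing $\xi$. For large $n$, their translates by $g_n^\xi$ all have length at least $\ell_0$. Thus $k\le1/\ell_0$.
\end{proof}

We define the \emph{area measure} $\mu$ to be the probability measure on $S^1$ proportional to
$$B\longmapsto\int_{S^2}\#\bigl(B\cap\Omega^{-1}(\xi)\bigr)\,d\sigma(\xi).$$
The integrand is measurable for Borel $B$: it is the increasing limit, over finer and finer partitions of $S^1$ into arcs $I$, of the sum of the indicator functions of the analytic sets $\Omega(B\cap I)$. The total mass is finite by Lemma~\ref{lem:fibers}, and positive because $\Omega$ is onto. The measure $\mu$ vanishes on every fiber of $\Omega$, so it has no atoms. Changing variables on $S^2$ gives
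\begin{equation}\label{eq:conformal}
\mu(gB)=\int_B|g'(\Omega(x))|^2\,d\mu(x).
\end{equation}

\begin{lem}\label{lem:holder}
Every arc $I$ satisfies $(\diam\Omega(I))^2\lesssim\mu(I)$.
\end{lem}

\begin{proof}
The support of $\mu$ is invariant. By Lemma~\ref{lem:gaps}, an arc on which $\Omega$ is not constant has positive measure. Partition $S^1$ into finitely many arcs whose images have diameter less than $c_0/3$. An arc whose image has diameter at least $c_0$ contains a member of the partition on which $\Omega$ is not constant. Hence all such arcs have measure at least some $c_1>0$.

Now let $\delta=\diam\Omega(I)>0$. Choose $\xi\in\Omega(I)$ and the least $n$ with $2e^{-n}<\delta$, so that $e^{-n}\asymp\delta$. Lemma~\ref{lem:rays}\eqref{p:der},\eqref{p:blow} and \eqref{eq:conformal} give $c_1\le\mu(g_n^\xi I)\lesssim e^{2n}\mu(I)$.
\end{proof}

\begin{prop}\label{prop:model}
If the action is minimal, then $h(x)=\mu([0,x])$ defines a homeomorphism of $S^1$ conjugating it to a $C^{3/2}$ action, and
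\begin{equation}\label{eq:model}
D(hgh^{-1})(h(x))=|g'(\Omega(x))|^2.
\end{equation}
\end{prop}

\begin{proof}
The measure $\mu$ has full support and no atoms, so $h$ is a homeomorphism sending $\mu$ to Lebesgue measure. Formula \eqref{eq:model} follows from \eqref{eq:conformal}, whose integrand is continuous. The map $\Omega\circ h^{-1}$ is $1/2$--H\"older by Lemma~\ref{lem:holder}, and $|g'|^2$ is smooth and positive.
\end{proof}

We call $h$ the \emph{area coordinate}.

\subsection{Short arcs}
Fix $r>0$ so small that $\sigma(sB)<1/4$ for every ball $B\subseteq S^2$ of radius $r$ and every $s\in S_0$. A closed, positively oriented arc $J=[x,y]$ is \emph{short} if $\diam\Omega(J)\le r/2$. For such an arc we put
$$D_J=\{\xi\in S^2:|\xi-\Omega(x)|\ge r\},\qquad \Gamma_n(J)=\{g_n^\xi:\xi\in D_J\}.$$
Then $\sigma(D_J)>3/4$, and Lemma~\ref{lem:rays}\eqref{p:der} shows that
\begin{equation}\label{eq:contract}
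|g'(\Omega(z))|\asymp e^{-n}\qquad(g\in\Gamma_n(J),\ z\in J).
\end{equation}
The next lemma requires no regularity of the action.

\begin{lem}\label{lem:mult}
There is an integer $k_0$ such that, for each short arc $J$ and each $n$, every point of $S^1$ belongs to $gJ$ for at most $k_0$ elements $g\in\Gamma_n(J)$.
\end{lem}

\begin{proof}
Suppose $z\in gJ$. By \eqref{eq:contract} we have $|(g^{-1})'(\Omega(z))|\asymp e^n$. Also $1-|go|=1-|g^{-1}o|\asymp e^{-n}$. Then \eqref{eq:poisson} gives $|go-\Omega(z)|\asymp e^{-n}$, so $go$ is at bounded hyperbolic distance from $p_n(\Omega(z))$. The number of such $g$ is uniformly bounded.
\end{proof}

\section{Jump cocycles and potentials at infinity}\label{s:jump}

We now give an analogue of the potential argument of~\cite{DEKK} for cocycles of finite variation. Let $c\colon\Gamma\times S^1\to\R$ satisfy
$$c(g_1g_2,x)=c(g_1,g_2x)+c(g_2,x).$$
We say that $c$ has finite $p$--variation if each function $c(g,\cdot)$ does. These functions are then bounded, so $c$ has finite $q$--variation for all $q\ge p$. Implicit constants may depend on $c$.

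\subsection{Jumps across arcs}
The \emph{jump} of $g$ across a closed arc $J=[x,y]$ is $\JJ(g,J)=c(g,y)-c(g,x)$. It is additive under subdivision of $J$, and
\begin{equation}\label{eq:cocycle}
\JJ(g_1g_2,J)=\JJ(g_1,g_2J)+\JJ(g_2,J).
\end{equation}
With $S$ as in Lemma~\ref{lem:rays}, define
$$w(I)=\max_{s\in S}\osc(c(s,\cdot),I),\qquad w_n(J,\xi)=w(g_n^\xi J).$$
From \eqref{eq:cocycle} we obtain
\begin{equation}\label{eq:step}
|\JJ(g,J)-\JJ(g_n^\xi,J)|\le w_n(J,\xi)\qquad(g\in Sg_n^\xi).
\end{equation}

\begin{lem}\label{lem:energy}
If $c$ has finite $p$--variation, then every short arc $J$ satisfies
$$\int_{D_J}w_n(J,\cdot)^p\,d\sigma\lesssim e^{-2n},\qquad
\int_{D_J}w_n(J,\cdot)\,d\sigma\lesssim e^{-2n/p}.$$
\end{lem}

\begin{proof}
By Lemma~\ref{lem:mult}, the arcs $gJ$ with $g\in\Gamma_n(J)$ split into at most $2k_0$ families of disjoint arcs. Indeed, at most $k_0$ of them contain $0$, and the others can be colored greedily from left to right with $k_0$ colors. Hence $\sum_{g\in\Gamma_n(J)}w(gJ)^p\lesssim1$. The first estimate follows from Lemma~\ref{lem:rays}\eqref{p:shadow}, and the second from H\"older's inequality.
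\end{proof}

\subsection{Potentials}
In this subsection $c$ has finite $2$--variation. For a short arc $J$, set
$$N_n(J,\xi)=\JJ(g_n^\xi,J),\qquad
E(J)=\liminf_{n\to\infty}e^n\int_{D_J}w_n(J,\cdot)\,d\sigma.$$
By Lemma~\ref{lem:energy}, the function $\sum_nw_n(J,\cdot)$ is integrable on $D_J$, with integral bounded independently of $J$. We have $N_0=0$, and $|N_{n+1}-N_n|\le w_n$ by \eqref{eq:step}. So $N_n(J,\cdot)$ converges almost everywhere and in $L^1(D_J)$ to a function $N(J,\cdot)$ of uniformly bounded $L^1$ norm.

The following lemma is our substitute for one-endedness.

\begin{lem}\label{lem:constant}
If $E(J)=0$, then $N(J,\cdot)$ is almost everywhere constant on $D_J$.
\end{lem}

\begin{proof}
Write $J=[x,y]$. Stereographic projection from $\Omega(x)$ is a bi-Lipschitz map from $D_J$ onto a round disk $D\subseteq\R^2$, and we work in this chart. Fix a vector $v$. There are integers $k_n$ with $k_n=O(e^n)$ such that any two points of $D$ differing by $v/k_n$ are at chordal distance at most $e^{-n}$. If $\xi$ and $\xi+v$ lie in $D$, then so does the segment between them. Lemma~\ref{lem:rays}\eqref{p:nbr} and \eqref{eq:step} give
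$$|N_n(J,\xi+v)-N_n(J,\xi)|\le\sum_{j=0}^{k_n-1}w_n(J,\xi+jv/k_n).$$
Integrating, we find
$$\int_{D\cap(D-v)}|N_n(J,\xi+v)-N_n(J,\xi)|\,d\xi\le k_n\int_Dw_n(J,\xi)\,d\xi.$$
The right side tends to zero along a subsequence. Thus $N(J,\xi+v)=N(J,\xi)$ for almost every $\xi\in D\cap(D-v)$. As $v$ is arbitrary, Fubini's theorem completes the proof.
\end{proof}

\begin{prop}\label{prop:potential}
If $E(J)=0$ for every short arc $J$, then there is a bounded function $N$ on the set of all closed arcs such that
\begin{equation}\label{eq:potential}
\JJ(g,J)=N(J)-N(gJ)
\end{equation}
for every $g\in\Gamma$ and every closed arc $J$.
\end{prop}

\begin{proof}
For a short arc $J$, let $N(J)$ be the constant given by Lemma~\ref{lem:constant}. These constants are uniformly bounded. If $J$ is subdivided into $J_1$ and $J_2$, then $N_n(J,\xi)=N_n(J_1,\xi)+N_n(J_2,\xi)$. The three associated disks have an intersection of positive measure, so $N(J)=N(J_1)+N(J_2)$. Therefore $N$ extends uniquely to an additive function on all closed arcs. The extension is bounded, since every arc can be cut into a bounded number of short arcs.

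Let $s\in S_0$, and suppose first that $J$ and $sJ$ are both short. Applying \eqref{eq:step} to the element $g_n^{s\xi}s$ and using \eqref{eq:cocycle}, we obtain
$$|\JJ(s,J)+N_n(sJ,s\xi)-N_n(J,\xi)|\le w_n(J,\xi).$$
The set $D_J\cap s^{-1}D_{sJ}$ has positive measure by the choice of $r$, and $w_n(J,\xi)\to0$ almost everywhere on it. Passing to the limit proves \eqref{eq:potential} for $s$ and $J$. A fine subdivision gives the same identity for an arbitrary arc $J$. Since $S_0$ generates $\Gamma$, the general case follows from \eqref{eq:cocycle}.
\end{proof}

\subsection{The derivative cocycle}
For the derivative, a bounded potential cannot exist.

\begin{prop}\label{prop:positive}
Suppose that the action is of class $V_2$, and let $c(g,x)=\log D^+g(x)$. Then there is a short arc $J$ with $E(J)>0$ and $\mu(J)>0$.
\end{prop}

\begin{proof}
The chain rule for right derivatives of increasing maps shows that $c$ is a cocycle. Suppose that $E$ vanishes on all short arcs. By Proposition~\ref{prop:potential}, there is $L$ such that $\sup D^+g\le L\inf D^+g$ for all $g$. The mean value inequality for right derivatives gives $\inf D^+g\le1$, and then shows that every element of $\Gamma$ is $L$--Lipschitz.

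For a nondegenerate short arc $J$ we thus have $|gJ|\ge|J|/L$, so $\#\Gamma_n(J)\le k_0L/|J|$ by Lemma~\ref{lem:mult}. But Lemma~\ref{lem:rays}\eqref{p:shadow} gives $\#\Gamma_n(J)\gtrsim e^{2n}$, a contradiction.

Hence $E(J)>0$ for some short arc $J$. Move its terminal point forward until $\diam\Omega(J)=r/2$. This leaves $D_J$ unchanged and does not decrease $E(J)$. Now $\mu(J)>0$ by Lemma~\ref{lem:holder}.
\end{proof}

\begin{cor}\label{cor:sharp}
A Cannon--Thurston action is not of class $V_p$ for any $p<2$.
\end{cor}

\begin{proof}
Such an action would be of class $V_2$. Since $e^ne^{-2n/p}\to0$, Lemma~\ref{lem:energy} would give $E(J)=0$ for every short arc, contrary to Proposition~\ref{prop:positive}.
\end{proof}

\section{Recognition of Cannon--Thurston actions}\label{s:euler}

Our goal in this section is a group all of whose faithful actions on $S^1$ are Cannon--Thurston actions. Besides Mostow rigidity~\cite{Mostow}, we use two classical results. In both, $\Sigma$ is a closed orientable hyperbolic surface and $\Pi=\pi_1(\Sigma)$.

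\begin{thm}[Thurston, see \cite{Otal}; Cannon--Thurston~\cite{CT}]\label{thm:ct}
The mapping torus of a pseudo-Anosov homeomorphism of $\Sigma$ is hyperbolic. For every hyperbolic mapping torus of $\Sigma$, there is a continuous $\Pi$--equivariant surjection $\Omega_0\colon\partial\Pi\to S^2$.
\end{thm}

\begin{thm}[Milnor--Wood~\cite{Wood}; Matsumoto~\cite{Matsumoto}]\label{thm:matsumoto}
Every action $\rho$ of $\Pi$ on $S^1$ satisfies $|\eu(\rho)|\le|\chi(\Sigma)|$. Equality holds if and only if there is a continuous, monotone, $\Pi$--equivariant map $\pi\colon S^1\to\partial\Pi$ of degree $\pm1$.
\end{thm}

Suppose that $\Gamma$ is a cocompact Kleinian group containing the fundamental group of a mapping torus of $\Sigma$ with finite index, and that $\Pi$ is normal in $\Gamma$. Conjugation defines the Nielsen action of $\Gamma$ on $\partial\Pi$, which is minimal.

\begin{prop}\label{prop:euler}
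In this situation, let $\rho$ be an action of $\Gamma$ on $S^1$ with $|\eu(\rho|_\Pi)|=|\chi(\Sigma)|$. Then $\rho$ is a Cannon--Thurston action. If $\rho$ is minimal, then it is topologically conjugate to the Nielsen action.
\end{prop}

\begin{proof}
We first check that $\Omega_0$ is $\Gamma$--equivariant. For $1\ne\gamma\in\Pi$, choose a point of $\partial\Pi$ such that neither it nor its image is fixed by $\gamma$. Iterating $\gamma$ shows that $\Omega_0$ sends the attracting point $\gamma^+\in\partial\Pi$ to the attracting point of $\gamma$ in $S^2$. Applying this also to $g\gamma g^{-1}$, we get $\Omega_0(g\gamma^+)=g\,\Omega_0(\gamma^+)$ for all $g\in\Gamma$. The points $\gamma^+$ are dense, so equivariance follows.

Next let $\pi$ be given by Theorem~\ref{thm:matsumoto}, let $g\in\Gamma$, and put $\pi'=g^{-1}\circ\pi\circ\rho(g)$. This map is again continuous, monotone, $\Pi$--equivariant and of degree $\pm1$. The set $Z=\{x:\pi(x)=\pi'(x)\}$ is closed and $\Pi$--invariant. It is nonempty: given $y\in S^1$, choose $\gamma\in\Pi$ fixing neither $\pi(y)$ nor $\pi'(y)$, and take a limit point of $\rho(\gamma)^ny$ as $n\to\infty$. By minimality of $\Pi$ on $\partial\Pi$, both $\pi$ and $\pi'$ map $Z$ onto $\partial\Pi$. Being monotone of degree $\pm1$, both are then constant on the closure of each component of $S^1\setminus Z$. Hence $\pi=\pi'$.

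It follows that $\pi$ and $\Omega_0\circ\pi$ are $\Gamma$--equivariant. The set where $\pi$ is locally constant is a proper open invariant set. If $\rho$ is minimal, this set is empty and $\pi$ is a homeomorphism.
\end{proof}

We now use torsion to force the Euler number to be extremal, a device found in~\cite{CalForcing,MW}. Consider the cocompact Fuchsian group
$$\Delta=\langle a_1,\ldots,a_5\mid a_1^2=\cdots=a_5^2=a_1a_2a_3a_4a_5=1\rangle.$$
Its quotient orbifold is a sphere with five cone points of order two, and has Euler characteristic $-1/2$. The abelianization of $\Delta$ is $(\Z/2)^4$, and each $a_i$ survives in it. So $\Pi=[\Delta,\Delta]$ is torsion-free of index $16$, and $\Sigma=\HH^2/\Pi$ has Euler characteristic $-8$.

Choose an orientation-preserving pseudo-Anosov homeomorphism of the sphere with the five cone points marked. A lift of it to $\HH^2$ induces an automorphism $\phi$ of $\Delta$. Let $\Gamma_\phi=\Delta\rtimes_\phi\Z$.

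\begin{prop}\label{prop:example}
The group $\Gamma_\phi$ is isomorphic to a cocompact Kleinian group to which Proposition~\ref{prop:euler} applies. Every faithful action $\rho$ of $\Gamma_\phi$ on $S^1$ satisfies $|\eu(\rho|_\Pi)|=|\chi(\Sigma)|$.
\end{prop}

\begin{proof}
The subgroup $\Pi$ is characteristic in $\Delta$, hence normal in $\Gamma_\phi$. The chosen lift descends to a pseudo-Anosov homeomorphism of $\Sigma$, whose mapping torus has fundamental group $\Pi\rtimes_\phi\Z$. By Theorem~\ref{thm:ct}, this finite-index subgroup is a cocompact Kleinian group. Mostow rigidity, applied to its normal core, extends its inclusion to a homomorphism $\Gamma_\phi\to\Isom(\HH^3)$ with finite kernel and discrete cocompact image. The kernel consists of torsion elements, so it is a finite normal subgroup of $\Delta$ and is therefore trivial.

Let $\rho$ be faithful. Each $\rho(a_i)$ has order two, and so has a lift $\tilde a_i$ to $\R$ with translation number $1/2$. The product $\tilde a_1\cdots\tilde a_5$ is translation by an integer $k$. The orbifold Euler number of $\rho|_\Delta$ is then $\pm(k-5/2)$, and it is multiplied by the index on passing to a finite-index subgroup; see~\cite{MW}. Thus
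$$|\eu(\rho|_\Pi)|=16\,|k-5/2|\ge8=|\chi(\Sigma)|.$$
Theorem~\ref{thm:matsumoto} gives the opposite inequality.
\end{proof}

\section{Length, area and rigidity}\label{s:rigid}

It remains to identify the actions of critical regularity. After doing so, we assemble the results announced in the introduction.

\begin{hyp}\label{hyp}
We are given a Cannon--Thurston action of class $C^{3/2}$, and $c(g,x)=\log Dg(x)$. We fix a short arc $J$ with $E(J)>0$ and $\mu(J)>0$, as provided by Proposition~\ref{prop:positive}. Implicit constants may now depend on $J$.
\end{hyp}

\begin{prop}\label{prop:rigid}
Under Hypothesis~\ref{hyp}, the action is minimal and its area coordinate is a $C^{3/2}$ diffeomorphism.
\end{prop}

The main step is to find many elements that contract the length of $J$ at the rate at which they contract its area. We write $m$ for Lebesgue measure on $S^1$.

\begin{lem}\label{lem:many}
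For all large $n$ there is a set $\GG_n\subseteq\Gamma_n(J)$ such that
$$Dg(x)\asymp e^{-2n}\quad(g\in\GG_n,\ x\in J),\qquad
m\Bigl(\bigcup_{g\in\GG_n}gJ\Bigr)\gtrsim1.$$
\end{lem}

\begin{proof}
Consider the functions $X_n=e^nw_n(J,\cdot)$ on $D_J$. Since $E(J)>0$, there is $\delta>0$ with $\int X_n\,d\sigma\ge2\delta$ for large $n$. Lemma~\ref{lem:energy} gives a constant $C$ with $\int X_n^2\,d\sigma\le C$. For $A_n=\{X_n\ge\delta\}$, the Cauchy--Schwarz inequality yields
$$2\delta\le\delta+\sqrt{C\sigma(A_n)}.$$
So $\sigma(A_n)\ge\delta^2/C$. As the action is $C^{3/2}$, we have $w(I)\lesssim|I|^{1/2}$ for all arcs $I$. Consequently
$$|g_n^\xi J|\gtrsim w_n(J,\xi)^2\gtrsim e^{-2n}\qquad(\xi\in A_n).$$

The function $W=\sum_kw_k(J,\cdot)$ is integrable on $D_J$. By Lemmas~\ref{lem:rays}\eqref{p:shadow} and~\ref{lem:mult}, the integrals of $\xi\mapsto e^{2n}|g_n^\xi J|$ over $D_J$ are bounded. By Markov's inequality, for a large constant $K$ the sets
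$$A_n'=\{\xi\in A_n: W(\xi)\le K,\ |g_n^\xi J|\le Ke^{-2n}\}$$
have measure at least $\delta^2/(2C)$. Let $\GG_n=\{g_n^\xi:\xi\in A'_n\}$.

For $g=g_n^\xi$ with $\xi\in A_n'$, the chain rule and Lemma~\ref{lem:rays}\eqref{p:nbr} give $\osc(\log Dg,J)\le W(\xi)\le K$. Since $|gJ|\asymp e^{-2n}$, we conclude that $Dg\asymp e^{-2n}$ on $J$. Finally, $\#\GG_n\gtrsim e^{2n}$ by Lemma~\ref{lem:rays}\eqref{p:shadow}. The bound on the measure of the union follows from Lemma~\ref{lem:mult}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Write $\mu=fm+\mu_s$ with $\mu_s$ singular. By the Lebesgue differentiation theorem, $m$--almost every $z$ satisfies
\begin{equation}\label{eq:lebesgue}
|\mu-f(z)m|(I)=o(|I|)
\end{equation}
as $I$ shrinks through arcs containing $z$; the left side denotes total variation. By Lemma~\ref{lem:many}, the points lying in $\bigcup_{g\in\GG_n}gJ$ for infinitely many $n$ form a set of positive Lebesgue measure. Choose such a point $z$ satisfying \eqref{eq:lebesgue}, together with $n_j\to\infty$ and $g_j\in\GG_{n_j}$ such that $z\in g_jJ$.

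For every Borel set $B\subseteq J$, formulas \eqref{eq:conformal} and \eqref{eq:contract} and Lemma~\ref{lem:many} give
$$\mu(g_jB)\asymp e^{-2n_j}\mu(B),\qquad m(g_jB)\asymp e^{-2n_j}m(B).$$
On the other hand, $\mu(g_jB)-f(z)m(g_jB)=o(e^{-2n_j})$ by \eqref{eq:lebesgue}. Letting $j\to\infty$, we obtain $\mu(B)\asymp f(z)m(B)$. Taking $B=J$ shows that $f(z)>0$. So $\mu$ and $m$ are comparable on $J$.

In particular, $\supp\mu$ contains $J$. Its boundary is a closed invariant set missing the interior of $J$. If this boundary were nonempty, Lemma~\ref{lem:gaps} would make $\Omega$ constant on $J$, contrary to $\mu(J)>0$. Hence $\supp\mu=S^1$, so $\Omega$ is constant on no open arc. By Lemma~\ref{lem:gaps} again, the action is minimal.

Finitely many translates of the interior of $J$ now cover $S^1$. It follows that $\mu=fm$ on the whole circle, with $u=\log f$ essentially bounded. By Lemma~\ref{lem:holder}, the map $\Omega$ is $1/2$--H\"older. So the cocycle
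$$b(g,x)=2\log|g'(\Omega(x))|-\log Dg(x)$$
is $1/2$--H\"older in $x$ for each $g$. Formula \eqref{eq:conformal} says that
\begin{equation}\label{eq:livsic}
u(gx)-u(x)=b(g,x)\quad\text{for almost every }x.
\end{equation}

For $\xi\in D_J$ and a subarc $I\subseteq J$, we have
$$|g_k^\xi I|\asymp\mu(g_k^\xi I)\asymp e^{-2k}\mu(I)\asymp e^{-2k}|I|.$$
The cocycle identity along $g_0^\xi,g_1^\xi,\ldots,g_n^\xi$ therefore gives
$$\osc(b(g_n^\xi,\cdot),I)\lesssim\sum_{k<n}e^{-k}|I|^{1/2}\lesssim|I|^{1/2}.$$
Thus the functions $b(g_j,\cdot)$ are uniformly $1/2$--H\"older on $J$. Moreover, \eqref{eq:lebesgue} implies
$$\int_J|f(g_jx)-f(z)|\,dm(x)\lesssim e^{2n_j}\int_{g_jJ}|f-f(z)|\,dm\longrightarrow0.$$
Along a subsequence, then, $u\circ g_j\to\log f(z)$ almost everywhere on $J$. By \eqref{eq:livsic},
$$u(x)=\log f(z)-\lim_{j\to\infty}b(g_j,x)$$
for almost every $x\in J$. So $u$ has a $1/2$--H\"older representative on $J$. By \eqref{eq:livsic} the same is true on every translate of $J$, and hence on $S^1$. The area coordinate has derivative $e^u$, and is therefore a $C^{3/2}$ diffeomorphism.
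\end{proof}

All the pieces are now in place.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~\eqref{p:exist} is Proposition~\ref{prop:model}. A topological conjugate of a Cannon--Thurston action is again one, so part~\eqref{p:sharp} is Corollary~\ref{cor:sharp}.

The minimality in part~\eqref{p:rigid} is contained in Proposition~\ref{prop:rigid}. Suppose that a homeomorphism $\psi$ conjugates $\rho$ to a $C^{3/2}$ action $\rho'$. Equip $\rho$ with a map $\Omega$, and $\rho'$ with $\Omega\circ\psi^{-1}$. Then $\psi$ sends the first area measure to the second. If $h$ and $h'$ are the area coordinates, the homeomorphism $h'\psi h^{-1}$ preserves Lebesgue measure, so it is an isometry. Both $h$ and $h'$ are $C^{3/2}$ diffeomorphisms by Proposition~\ref{prop:rigid}, and hence so is $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group} and Corollary~\ref{cor:euler}]
Let $\Gamma$ be either $\Gamma_\phi$ or $\pi_1(M)$. Its Nielsen action preserves orientation, is minimal, and has extremal Euler number on $\Pi$. It is a Cannon--Thurston action by Proposition~\ref{prop:euler}, so it is faithful and has a $C^{3/2}$ model.

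Let $\rho$ be any action of $\Gamma$ with extremal Euler number on $\Pi$. For $\Gamma_\phi$, this includes every faithful action, by Proposition~\ref{prop:example}. Proposition~\ref{prop:euler} and Theorem~\ref{thm:main}\eqref{p:sharp} show that $\rho$ is not $C^{1+\alpha}$ for any $\alpha>1/2$. If $\rho$ is $C^{3/2}$, then it is minimal, and so is topologically conjugate to the $C^{3/2}$ model of the Nielsen action. The conjugacy is a $C^{3/2}$ diffeomorphism by Theorem~\ref{thm:main}\eqref{p:rigid}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
A $C^1$ conjugacy preserves derivatives at fixed points. So Proposition~\ref{prop:rigid} and \eqref{eq:model} give $Dg(x)=|g'(\Omega(x))|^2$. The element $g$ is loxodromic and fixes $\Omega(x)$. Hence $|g'(\Omega(x))|=e^{\pm\ell}$, where $\ell$ is its translation length.
\end{proof}

\end{document}
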